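# Asymptotically Good Relaxed Locally Correctable Codes with Θ(log n) Queries

Claude

*Autonomous unpublished manuscript*

## Abstract

We construct explicit binary linear relaxed locally correctable codes with rate arbitrarily close to 1, constant radius, and $O(\log n)$ queries. The best previous bound was $(\log n)^{2+o(1)}$. We also improve the lower bound from $\Omega(\log n/\log\log n)$ to $\Omega(\log n)$ for all linear codes and for all non-adaptive decoders. The query complexity of asymptotically good linear relaxed locally decodable and correctable codes is therefore $\Theta(\log n)$. This answers questions of Cohen and Yankovitz and of Goldberg, Gur and Saraogi.

## 1. Introduction

A code $C\subseteq\mathbb F_2^n$ is a *relaxed locally correctable code* (RLCC) with $Q$ queries and radius $\delta$ if a randomized algorithm $D^w(i)$, reading at most $Q$ bits of $w$, satisfies the following for all $c\in C$ and $i\in[n]$.

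* If $w=c$, then $D^w(i)=c_i$ always.
* If $w$ and $c$ differ in at most $\delta n$ positions, then $\Pr[D^w(i)\in\{c_i,\bot\}]\ge 2/3$.

A *relaxed locally decodable code* (RLDC) is defined in the same way, with message bits in place of codeword bits. A linear RLCC is an RLDC under a systematic encoding. These notions come from [BGHSV, GRR]. As in the constant-rate works below, we do not limit the number of positions on which a corrupted word may yield $\bot$.

### Previous results

For constant rate and constant radius, the known bounds on $Q$ are as follows.

| Bound | Source |
|---|---|
| $(\log n)^{O(\log\log n)}$ | Gur, Ramnarayan, Rothblum [GRR] |
| $(\log n)^{O(\log\log\log n)}$ | Cohen, Yankovitz [CY1] |
| $O(\log^{69}n)$ | Kumar, Mon [KM] |
| $(\log n)^{2+o(1)}$ | Cohen, Yankovitz [CY2] |
| $\widetilde\Omega(\sqrt{\log n})$ | Gur, Lachish [GL]; Dall'Agnol, Gur, Lachish [DGL] |
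| $\Omega(\log n/\log\log n)$ | Goldberg, Gur, Saraogi: linear or non-adaptive [GGS1], general [GGS2] |

Cohen and Yankovitz ask for the least $e$ such that $(\log n)^{e+o(1)}$ queries suffice. Closing the quadratic gap is the open problem highlighted in [GGS1], and [GGS2] (November 2026) records the same gap.

### New results

**Theorem 1.** For every $\varepsilon\in(0,1/2)$ and $n\ge2$ there is a binary linear RLCC of length $n$, rate at least $1-\varepsilon$ and radius $\varepsilon^{O(1)}$, whose corrector makes $\varepsilon^{-O(1)}\log n$ non-adaptive queries. For fixed $\varepsilon$, a parity-check matrix can be computed in time $\mathrm{poly}(n)$.

Giving up explicitness, we reach the Gilbert–Varshamov bound. Let $H_2$ denote binary entropy.

**Corollary 2.** For all $\delta\in(0,1/2)$, $\varepsilon>0$ and large $n$, there is a binary linear RLCC with rate at least $1-H_2(\delta)-\varepsilon$, radius $\delta$, and $O_{\delta,\varepsilon}(\log n)$ queries.

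**Theorem 3.** Let $C:\{0,1\}^k\to\{0,1\}^n$ be an RLDC with radius $\delta$ and a non-adaptive $Q$-query decoder. The decoder may fail with probability $1/3$ even on codewords. Then
$$n\ \ge\ \frac{k}{1500}\,(\delta n)^{1/(300Q)}.$$

At constant rate and radius, Theorem 3 gives $Q=\Omega(\log n)$. Goldberg [Gol] showed that any $Q$-query relaxed decoder for a linear code can be replaced by a non-adaptive one with $O(Q)$ queries. So **the optimal query complexity is $\Theta(\log n)$ for linear codes, and also for arbitrary codes with non-adaptive decoders**. For nonlinear codes with adaptive decoders, Theorem 1 and [GGS2] leave only a factor $\log\log n$. In all cases $e=1$.

### The approach

Chen, Grigorescu and de Wolf [CGW] build error-correcting data structures by protecting blocks with a relaxed code and accessing them through a *pseudorandom probe scheme*. The noise seen through such probes is comparable to the global noise. They use the relaxed code as a black box. Our recursive construction of the relaxed code itself has a similar shape.

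We split the word into blocks of length at most $\sqrt n$. Each block gets a sequence of $O(\log n)$ probe distributions. The first is uniform on the block, and the last is nearly uniform on the whole word. If the block is noisy but the word is not, the noise seen along the sequence must cross a threshold. A constant number of queries detects the crossing.

Testing every scale is the idea of [KM], and using expander codes for the tests is the idea of [CY2]. Those constructions pay for new parity checks at each of about $\log n$ scales. Each scale can then afford redundancy only about $1/\log n$, and so costs about $\log n$ queries.

In our construction, *all scales between $\sqrt n$ and $n$ use the same parity checks*. Two ingredients make this possible:

* a square complex in which the paths of length $r$ form an expander, for every $r$ (Section 3);
* a high-rate local code that has good distance on the graph of every Möbius transformation (Section 2).

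### Notation

In Sections 2–4, fix an integer $s\ge2$ and put
$$q=4^{4s},\qquad d=q+1,\qquad \Delta=4^{3s}=q^{3/4},\qquad \mathbb P=\mathbb F_q\cup\{\infty\}.$$
The *density* of a binary vector on a set is its fraction of ones there.

## 2. The local code

The digit argument below adapts the analysis of lifted codes by Guo, Kopparty and Sudan [GKS]. The weight $\ell_2(x)^\mu$ in (1) is what lets it handle Möbius maps.

**Lemma 4.** There is a linear code $\mathcal L\subseteq\mathbb F_2^{\mathbb P\times\mathbb P}$ of codimension at most $\big(8s(15/16)^s+2/d\big)d^2$ with the following property. For every $z\in\mathcal L$ and $\pi\in\mathrm{PGL}_2(\mathbb F_q)$, the word $(z(x,\pi(x)))_{x\in\mathbb P}$ is zero or has weight greater than $\Delta$.

*Proof.* Require $z(x,y)=0$ whenever $x=\infty$ or $y=\infty$. These are at most $2d$ constraints. Write each $\pi$ as $\ell_1/\ell_2$, with $\ell_1,\ell_2$ polynomials of degree at most 1, and require
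$$\sum_{x\in\mathbb F_q,\ \ell_2(x)\ne0}x^i\,\ell_2(x)^{\mu}\,z(x,\pi(x))=0\qquad(0\le i<\Delta),\tag{1}$$
where $\mu=(4q-1)/3=1+4+\dots+4^{4s}$. The distance property follows from the Vandermonde determinant.

To bound the codimension, regard the left sides of (1) as $\mathbb F_q$-linear functionals on functions $\mathbb F_q^2\to\mathbb F_q$. The monomials $x^uy^v$ with $0\le u,v<q$ form a basis of this space. Call a monomial *good* if, for some $k\in\{3s,\dots,4s-1\}$, the coefficient of $4^k$ is zero in the base-4 expansions of both $u$ and $v$. All but a $(15/16)^s$ fraction of the monomials are good.

We claim that every functional vanishes on every good monomial. Since $\mu>v$, its value is
$$\sum_{x\in\mathbb F_q}x^{i+u}\ell_1(x)^v\ell_2(x)^{\mu-v}.$$
By Lucas's theorem, every exponent in the expanded polynomial has the form $E=i+u+v'+v''$, where the binary digits of $v'$ and $v''$ are dominated by those of $v$ and $\mu-v$, respectively.

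Let $K=4^{k+1}$, so that $K\mid q$ and $\Delta\le K/4$. Write $\langle\cdot\rangle$ for the least nonnegative residue modulo $K$. Goodness gives $\langle u\rangle,\langle v\rangle\le K/4-1$. Also $\langle\mu\rangle=(K-1)/3\ge\langle v\rangle$. Therefore
$$\langle v'\rangle+\langle v''\rangle\le\langle v\rangle+\langle\mu-v\rangle=\langle\mu\rangle<K/3,$$
and so $\langle E\rangle<5K/6-2$.

On the other hand, $E\le q/4+q+4q/3<3(q-1)$. The numbers $q-1$ and $2(q-1)$ have residues $K-1$ and $K-2$. Thus $E$ is not a positive multiple of $q-1$, and $\sum_{x\in\mathbb F_q}x^E=0$. This proves the claim.

The functionals therefore span a space of dimension at most $(15/16)^sq^2$. Each element of a basis imposes at most $\log_2q=8s$ binary constraints on a binary array. ∎

## 3. A square complex whose paths form expanders

We use a quaternionic lattice of the kind studied in [Mor, LSV, RSV]. Bondarenko, Grigorchuk and Vdovina [BGV] obtain Ramanujan graphs from the action of such lattices on levels of a tree, in odd characteristic. We need a version in characteristic 2 with an additional finite quotient, and we derive it here.

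### 3.1 The algebra and two cited theorems

For $a\in\mathbb F_{q^2}$ write $\bar a=a^q$. Let $R=\mathbb F_{q^2}[\tau]$ be the skew polynomial ring with $\tau a=\bar a\tau$. Its center is $\mathbb F_q[t]$, where $t=\tau^2$. It is an order in a quaternion algebra over $\mathbb F_q(t)$, with multiplicative reduced norm
$$\mathrm{Nrd}(z_0+z_1\tau)=z_0\bar z_0+t\,z_1\bar z_1\qquad(z_0,z_1\in\mathbb F_{q^2}[t]).$$
In particular, $\deg_t\mathrm{Nrd}(z)=\deg_\tau z$. For each prime $p\ne t$ of $\mathbb F_q[t]$, with completed local ring $\mathcal O_p$, we have $R\otimes\mathcal O_p\cong M_2(\mathcal O_p)$, and the norm becomes the determinant (see [LSV, §3]).

Fix distinct $\alpha,\beta\in\mathbb F_q^\times$, and set
$$A=\{a:a\bar a=\alpha\},\quad B=\{b:b\bar b=\beta\},\quad p_\alpha=1+\alpha t,\quad p_\beta=1+\beta t.$$
Both sets have $d$ elements. Write $[a]=1+a\tau$. In characteristic 2,
$$[a]^2=\mathrm{Nrd}[a]=p_\alpha\quad(a\in A),\qquad [b]^2=\mathrm{Nrd}[b]=p_\beta\quad(b\in B).$$

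We use two published results. Both hold equally with $\beta$ in place of $\alpha$. Let $I\in\mathbb F_q[t]$ be nonconstant and coprime to $tp_\alpha$.

**Fact R (Ramanujan property; [LSV, Theorem 6.2], the case of $\mathrm{PGL}_2$).** Let $\Gamma_I$ be the subgroup of $(R/IR)^\times/(\mathbb F_q[t]/I)^\times$ generated by the $[a]$, $a\in A$. Every eigenvalue of its Cayley graph with these generators is $\pm d$ or has absolute value at most $2\sqrt q$.

In the notation of [LSV], take $z^{-1}=a_0\tau$ for some $a_0\in A$, and $1+y=1/(\alpha t)$. Their generators $b_u$ are then our $[a]$. This case rests on Drinfeld's theorem and the classical Jacquet–Langlands correspondence.

**Fact S (strong approximation; [Pra], [Vig, Ch. III, §4]).** Every element of $\mathrm{SL}_2(\mathbb F_q[t]/I)\subseteq R/IR$ is the reduction of some $z\in R[1/p_\alpha]$ with $\mathrm{Nrd}(z)=1$ and $z\equiv1\pmod t$.

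This is strong approximation for the norm-one group, away from the split place $p_\alpha$.

**Lemma 5.** If $z\in R$ has constant term 1 and norm $p_\alpha^k$, then $z$ is a product of $k$ elements $[a]$ with $a\in A$.

*Proof.* If $k=0$, then $z$ has degree 0, so $z=1$. Otherwise write $z\equiv\zeta_0+\zeta_1\tau\pmod{p_\alpha}$ with $\zeta_0,\zeta_1\in\mathbb F_{q^2}$. The norm vanishes at $t=1/\alpha$, so $\zeta_1\bar\zeta_1=\alpha\zeta_0\bar\zeta_0$. Hence $\zeta_1=\zeta_0a$ for some $a\in A$. Since $p_\alpha=[a]^2$, we get $z=z'[a]$ for some $z'\in R$. Apply induction to $z'$. ∎

Identify $\mathbb P$ with $A$ through the Möbius map $x\mapsto a_0(x+\omega)/(x+\bar\omega)$, for fixed $a_0\in A$ and $\omega\in\mathbb F_{q^2}\setminus\mathbb F_q$. A Möbius map over $\mathbb F_{q^2}$ that preserves $A$ then corresponds to an element of $\mathrm{PGL}_2(\mathbb F_q)$, because it is determined by the images of three points. Call such permutations of $A$ *projective*.

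**Lemma 6.** For each $(a,b)\in A\times B$ there is a unique $(a',b')\in A\times B$ with
$$[a][b']=[b][a'].\tag{2}$$
For fixed $b$, the map $a\mapsto a'$ is projective.

*Proof.* Equation (2) says that $a+b'=b+a'$ and $a\,\overline{b'}=b\,\overline{a'}$. With $c=a+b\neq0$, its unique solution is $a'=\bar ac/\bar c\in A$ and $b'=\bar bc/\bar c\in B$. Substituting $\bar a=\alpha/a$ gives
$$a'=\frac{\alpha a+\alpha b}{\bar ba+\alpha}.$$
The determinant of this map is $\alpha(\alpha+\beta)\ne0$. ∎

### 3.2 The complex

Let $g\in\mathbb F_q[t]$ be irreducible of degree $m\ge2$, and put
$$G=(R/gR)^\times/\text{scalars}\cong\mathrm{PGL}_2(\mathbb F_{q^m})\cong\mathrm{SL}_2(\mathbb F_{q^m}).$$
The last isomorphism holds in characteristic 2. We have $|G|=q^{3m}-q^m$.

The complex has vertex set $G\times\mathbb Z_2\times\mathbb Z_2$.

* A *horizontal* edge with label $a\in A$ joins $(x,i,j)$ to $(x[a],i+1,j)$.
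* A *vertical* edge with label $b\in B$ joins $(x,i,j)$ to $(x[b],i,j+1)$.
* A *square* is a 4-cycle whose successive labels $a,b',a',b$ satisfy (2).

Labels do not depend on orientation, since $[a]$ and $[b]$ are involutions in $G$. Condition (2) is equivalent to $[a][b'][a'][b]=p_\alpha p_\beta$, which is invariant under rotating or reversing the cycle. By Lemma 6, a horizontal and a vertical edge with a common endpoint lie in exactly one square. So every edge lies in $d$ squares.

Call vertices and horizontal edges with $j=0$ *base* vertices and edges. Each square $\sigma$ has one base edge, $\mathrm{base}(\sigma)$. Let $\mathcal E$ be the set of base edges and $\mathcal S$ the set of squares. Then
$$|\mathcal E|=|G|d,\qquad M:=|\mathcal S|=|G|d^2.$$

Let $Z$ be the graph whose vertices are all the horizontal edges, with each square joining its two horizontal sides. A *ladder* of length $r\ge1$ is a non-backtracking walk
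$$(h_0,\sigma_1,h_1,\dots,\sigma_r,h_r)$$
in $Z$ with $h_0\in\mathcal E$. A *rail* of length $r$ is a non-backtracking walk along $r$ vertical edges, starting at a base vertex.

The two sides of a ladder are rails, one with $i=0$ and one with $i=1$. Conversely, a rail and a horizontal edge at its starting vertex determine a unique ladder. Let $Y_r$ be the graph whose vertices are the rails of length $r$ and whose edges are the ladders of length $r$. Both $Y_r$ and $Z$ are $d$-regular and bipartite.

**Proposition 7.** The graph $Z$ and all the graphs $Y_r$ are connected. Their eigenvalues other than $\pm d$ have absolute value at most $2\sqrt q$.

*Proof.* Exchanging $\alpha$ and $\beta$ turns $Z$ into $Y_1$, so it suffices to treat $Y_r$.

Consider the Bruhat–Tits tree at $p_\beta$, with standard vertex $o$. It is $d$-regular. Its sphere $\Sigma_r$ of radius $r$ about $o$ is the projective line over $\mathbb F_q[t]/p_\beta^r$, with the natural action of $\mathrm{GL}_2(\mathcal O_{p_\beta})$ [Ser, Ch. II, §1]. Each $[a]$ has unit determinant, so it fixes $o$.

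Each $[b]$ has determinant $p_\beta$. It maps $o$ to the neighbor given by the image of $[b]$ modulo $p_\beta$. Modulo $p_\beta$, the matrix $[b]$ is nonzero and has square zero, so its image equals its kernel. For $b_1\ne b_2$, the product $[b_1][b_2]$ is nonzero modulo $p_\beta$, because its $\tau$-coefficient is $b_1+b_2$. Thus the $d$ neighbors $[b]o$ are distinct, and $[b]$ swaps $o$ with $[b]o$. It follows that
$$w=b_1\cdots b_r\ \longmapsto\ [w]o:=[b_1]\cdots[b_r]\,o$$
is a bijection from words with no two equal adjacent letters onto $\Sigma_r$. Rails are thereby identified with $G\times\Sigma_r\times\mathbb Z_2$.

Suppose a ladder has rails with label words $w,w'$, and that $h_0,h_r$ have labels $a,a^*$. Repeated use of (2) gives $[a][w']=[w][a^*]$, and hence $[w']o=[a][w]o$. So $Y_r$ is the bipartite double cover of the Schreier graph, with generators $[a]$, of the action
$$\gamma\cdot(x,v)=(x\gamma^{-1},\gamma v)\qquad\text{on }G\times\Sigma_r.$$
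This is an action of $\Gamma_I$ for $I=gp_\beta^r$. Every eigenvalue of a Schreier graph is an eigenvalue of the Cayley graph, so Fact R gives the eigenvalue bound.

For connectivity, we show that words of even length act transitively. The group
$$\mathrm{SL}_2(\mathbb F_q[t]/I)=\mathrm{SL}_2(\mathbb F_{q^m})\times\mathrm{SL}_2(\mathbb F_q[t]/p_\beta^r)$$
is transitive on $G\times\Sigma_r$. Lift any of its elements to $z$ as in Fact S. For large $k$, the element $p_\alpha^kz$ lies in $R$, has constant term 1, and has norm $p_\alpha^{2k}$. By Lemma 5 it is a product of $2k$ generators. It acts as $z$ does, because scalars act trivially. ∎

## 4. From length $n$ to length $\sqrt n$

### 4.1 The code and its blocks

The coordinates are $\Omega=\mathcal E\times\mathcal S$, so the length is $N=|G|^2d^3=M^2/d$. Let $\mathcal C\subseteq\mathbb F_2^\Omega$ consist of the words $z$ that satisfy two families of constraints.

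**(H)** Let $x$ be a base vertex and $\nu$ a vertical edge with the same value of $i$. The $d\times d$ array $(z(e,\sigma))_{e\ni x,\ \sigma\ni\nu}$ lies in $\mathcal L$. Its rows are indexed by the label of $e$, and its columns by the label of $\mathrm{base}(\sigma)$.

**(V)** For every $e\in\mathcal E$ and every horizontal edge $h$, we have $\sum_{\sigma\ni h}z(e,\sigma)=0$.

Each coordinate lies in two arrays and in two (V) checks. By Lemma 4,
$$\operatorname{codim}\mathcal C\le\big(16s(15/16)^s+6/d\big)N.\tag{3}$$

For $y\in G$ and $u\in\mathbb F_{q^2}^\times/\mathbb F_q^\times$, consider the map $\phi(x,i,0)=(yxu^{-1},i,0)$. Since $u[a]u^{-1}=[au/\bar u]$, it is an automorphism of the graph of base vertices and base edges. It changes labels by the projective map $a\mapsto au/\bar u$.

The map $u\mapsto u/\bar u$ is a bijection onto the elements of norm 1. So for any two base edges, exactly one such $\phi$ takes the first to the second. The *blocks*
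$$S_\phi=\{(\phi(\mathrm{base}(\sigma)),\sigma):\sigma\in\mathcal S\}$$
therefore partition $\Omega$ into sets of size $M$.

### 4.2 The probe scheme

Fix $\phi$. Map ladders of length $r$ to coordinates by
$$\psi_r(h_0,\sigma_1,\dots,\sigma_r,h_r)=(\phi(h_0),\sigma_r).$$
In particular, $\psi_1$ is a bijection onto $S_\phi$.

The $d$ ladders at a given rail map to $d$ distinct entries of one (H) array. This is the array of $\phi(x)$ and $\nu$, where $x$ is the rail's first vertex and $\nu$ is its last edge. By Lemma 6, the label of each $h_k$ is a projective function of the label of $h_0$. The base edge of $\sigma_r$ is $h_{r-1}$ or $h_r$, according to the parity of $r$. Hence **these $d$ entries form the graph of an element of $\mathrm{PGL}_2(\mathbb F_q)$**. This is why the same constraints serve every $r$.

Define two tests on a word $w\in\mathbb F_2^\Omega$.

* $\mathsf{Rail}_r$: choose a uniform rail of length $r$ and read these $d$ entries. Reject unless they are the restriction of a word of $\mathcal L$.
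* $\mathsf{Rung}_r$: choose a uniform ladder of length $r$. Reject if the (V) check for $(\phi(h_0),h_r)$ fails.

Each test reads $d$ bits and always accepts codewords.

Write $w=c+\xi$ with $c\in\mathcal C$. Call a ladder *erroneous* if $\xi$ equals 1 at its image. Let $f_r$ be the fraction of ladders of length $r$ that are erroneous. Thus $f_1$ is the density of $\xi$ on $S_\phi$. Put $L=1+\lceil\log_2|V(Z)|\rceil=O(\log N)$.

**Lemma 8.**

1. If $f_r\le1/q$, then $\mathsf{Rail}_r$ rejects with probability at least $f_r/4$.
2. $\mathsf{Rung}_r$ rejects with probability at least $f_r-qf_{r+1}$.
3. $f_L$ is at most twice the density of $\xi$ on $\Omega$.

*Proof.* (1) This is the expander-code argument of [SS], used for testing as in [CY2]. Let $Y_r$ have $v$ vertices, and let $F$ be its set of erroneous edges, so $|F|=f_rvd/2$. Let $T$ be the set of vertices meeting more than $\Delta$ edges of $F$. Then $|T|\le2|F|/\Delta$.

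By Proposition 7, the second-largest eigenvalue of $Y_r$ is at most $2\sqrt q$. So the number of edges inside $T$ is at most
$$\frac{|T|}{2}\Big(\frac{d|T|}{v}+2\sqrt q\Big)\le|F|\Big(\frac{f_rd^2}{\Delta^2}+\frac{2\sqrt q}{\Delta}\Big)\le|F|\big(4q^{-1/2}+2q^{-1/4}\big)\le\frac{|F|}2 .$$
At least half the edges of $F$ thus have an endpoint outside $T$. Hence at least $|F|/(2d)=f_rv/4$ vertices meet between 1 and $\Delta$ erroneous edges. By Lemma 4 and linearity, the test rejects at each of them.

(2) A ladder of length $r$ has $q$ extensions to length $r+1$. Its image and their images are exactly the $d$ coordinates of its (V) check. If the ladder is erroneous and the check holds, then some extension is erroneous. The fraction of ladders with an erroneous extension is at most $qf_{r+1}$.

(3) Let $\ell=L-1$ and $v=|V(Z)|=2M/d$. The matrix counting non-backtracking walks of length $\ell$ in $Z$ is $P_\ell$ applied to the adjacency matrix, where
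$$P_\ell(2\sqrt q\,x)=q^{\ell/2}\big(U_\ell(x)-U_{\ell-2}(x)/q\big)$$
and $U_\ell$ is the Chebyshev polynomial of the second kind. This standard formula follows from $P_1=X$, $P_2=X^2-d$, and $P_{k+1}=XP_k-qP_{k-1}$ for $k\ge2$.

At the simple eigenvalues $\pm d$ we have $|P_\ell|=dq^{\ell-1}$, which is the number of walks from a vertex. At all other eigenvalues, $|P_\ell|\le2(\ell+1)q^{\ell/2}$. So for every horizontal edge $h$,
$$\Pr[h_\ell=h\mid h_0]\le\frac2v+2(\ell+1)q^{-\ell/2}\le\frac2v+2^{-\ell}\le\frac3v .$$
By parity, only one side of a given square $\sigma$ can be $h_\ell$. Hence $\Pr[\sigma_L=\sigma\mid h_0]\le3/(qv)\le2/M$. Since $\phi(h_0)$ is uniform on $\mathcal E$, each coordinate is the image of a uniform ladder with probability at most $2/N$. ∎

**Lemma 9.** For every block $S_\phi$ and every $\eta\in(0,1)$, there is a non-adaptive test with $O(q/\eta+q^3\log N)$ queries that always accepts codewords. If $\xi$ has density at most $1/(2q)$ on $\Omega$ and at least $\eta$ on $S_\phi$, the test rejects $c+\xi$ with probability at least $2/3$.

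*Proof.* Run $\mathsf{Rail}_1$ independently $\lceil8/\eta\rceil$ times. For each $r\le L$, also run $\mathsf{Rail}_r$ and $\mathsf{Rung}_r$ independently $16q^2$ times. Reject if any run rejects.

If $f_1\le1/q$, each run of $\mathsf{Rail}_1$ rejects with probability at least $\eta/4$.

Otherwise, since $f_L\le1/q$, there is an $r<L$ with $f_r>1/q\ge f_{r+1}$. If $f_{r+1}\le1/(2q^2)$, then $\mathsf{Rung}_r$ rejects with probability at least $1/(2q)$. If not, then $\mathsf{Rail}_{r+1}$ rejects with probability at least $1/(8q^2)$.

In every case the repetitions reject with probability at least $1-e^{-2}>2/3$. ∎

### 4.3 All lengths

**Proposition 10.** Let $n\ge q^{17}$. There is a linear code of length $n$ and codimension at most $17s(15/16)^sn$ with the following properties.

* Some coordinates are *frozen* to zero. The others are partitioned into blocks of a common size, which is at most $\sqrt n$.
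* For each block and each $\eta\in(0,1)$, there is a non-adaptive test with $O(q/\eta+q^3\log n)$ queries that always accepts codewords. It rejects with probability at least $2/3$ if the error has density at most $q^{-17}$ overall and at least $\eta$ on the block.

*Proof.* The available lengths $N_m=(q^{3m}-q^m)^2d^3$ satisfy $dN_2\le q^{17}$ and $N_{m+1}\le2q^6N_m$. Choose the largest $m\ge2$ with $dN_m\le n$, and put $N=N_m$. Then $N\ge n/(4q^7)$ and $M=\sqrt{dN}\le\sqrt n$.

Take $\lfloor n/N\rfloor$ disjoint copies of $\mathcal C$, and freeze the remaining coordinates. There are fewer than $n/d$ of these, so the codimension bound follows from (3).

An error of overall density at most $q^{-17}$ has density at most $4q^{-10}\le1/(2q)$ on each copy. Apply Lemma 9 to the copy that contains the block. ∎

## 5. The upper bounds

**Proof of Theorem 1.** Choose an integer $s_0\ge2$, with $s_0=O(\log(1/\varepsilon))$, such that
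$$300\sum_{s\ge s_0}17s(15/16)^s\le\varepsilon .$$
For $j\ge0$ put
$$s_j=s_0+\lfloor j/300\rfloor,\qquad q_j=2^{8s_j},\qquad\theta_j=q_j^{-17}.$$

*Construction.* The only level-0 block is $[n]$, of size $n_0=n$. If $n_j\ge1/\theta_j$, impose on every level-$j$ block the code of Proposition 10 with parameter $s_j$. The blocks of these codes are the level-$(j+1)$ blocks, and they have a common size $n_{j+1}\le\sqrt{n_j}$. Stop at the first level $J$ with $n_J<1/\theta_J$.

Blocks of the same level are disjoint. So the total codimension is at most $\sum_j17s_j(15/16)^{s_j}n\le\varepsilon n$. Every field, group and list of constraints used has size polynomial in $n$ and can be enumerated in polynomial time.

*Corrector.* If coordinate $i$ is frozen at some level, output 0. Otherwise let $[n]=S_0\supset S_1\supset\dots\supset S_J$ be the blocks containing $i$. For each $j<J$, run the test of Proposition 10 on $w|_{S_j}$, for the block $S_{j+1}$ and with $\eta=\theta_{j+1}$. Output $\bot$ if any test rejects, and $w_i$ otherwise.

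*Correctness.* On a codeword the output is always correct. Suppose $w=c+\xi$, where $\xi$ has density at most $\theta_0=\varepsilon^{O(1)}$. A wrong output is possible only if $i$ is not frozen and $\xi_i=1$. In that case $\xi$ has density at least $1/n_J>\theta_J$ on $S_J$. So for some $j<J$, its density is at most $\theta_j$ on $S_j$ and greater than $\theta_{j+1}$ on $S_{j+1}$. The level-$j$ test then rejects with probability at least $2/3$.

*Queries.* Level $j$ uses $O(q_{j+1}^{18}\log n_j)$ queries. We have $\log n_j\le2^{-j}\log n$ and
$$q_{j+1}^{18}\le q_0^{18}\,2^{144(j+1)/300}\le2q_0^{18}\,2^{j/2}.$$
The sum over $j$ is $O(q_0^{18}\log n)=\varepsilon^{-O(1)}\log n$. ∎

**Proof of Corollary 2.** As in [KM], we add one outer layer of checks. Start with the code of Theorem 1, of radius $\theta$. We may assume $\theta<\delta$. Add $m=\lceil(H_2(\delta)+\varepsilon)n\rceil$ independent random parity checks, each the sum of $b$ independent uniform coordinates.

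Fix a small $\gamma>0$, and take the constant $b$ large enough that $(1-2\theta)^b\le2\gamma$. An error of density in $[\theta,\delta]$ then satisfies each check with probability at most $1/2+\gamma$. The probability that it violates at most $\gamma m$ checks is at most
$$2^{H_2(\gamma)m}(1/2+\gamma)^{(1-\gamma)m}\le2^{-(H_2(\delta)+\varepsilon/2)n},$$
provided $\gamma$ is small enough in terms of $\varepsilon$. There are at most $2^{H_2(\delta)n}$ such errors. So we can fix the checks so that each of these errors violates more than a $\gamma$ fraction.

The corrector samples $\lceil2/\gamma\rceil$ of the new checks and outputs $\bot$ if one fails. Otherwise it runs the corrector of Theorem 1. The rate is at least $1-H_2(\delta)-3\varepsilon$ for large $n$. Rescale $\varepsilon$. ∎

**A consequence for data structures.** Take any deterministic static data structure with $S$ bits and $T$ bit-probes, and encode it systematically with Theorem 1. This uses $(1+O(\varepsilon))S+O(1)$ bits and $O_\varepsilon(T\log S)$ probes. Without noise, every answer is correct. Under a constant fraction of adversarial noise, every answer is correct or $\bot$ with probability at least $2/3$, because the first corrupted probe is detected with that probability. These are Conditions 1, 2 and 4 of [CGW, Definition 1]. We do not claim their Condition 3.

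## 6. The lower bound

We follow the sampling strategy of [GL] and use a version of the threshold argument of [GGS1]. Weighted estimates and Fano's inequality are used as in [GGS2]. Ranked spreadness and a test that needs only lower tails appear in Carenini's work on property testers, as described in [GGS2, §2.3].

Our improvement comes from choosing one threshold that controls both the number of heavy coordinates and the overlaps between query sets. This avoids any loss polynomial in $Q$ or $\log n$.

**Proof of Theorem 3.** Put $J=300Q$ and $\kappa=(\delta n)^{1/J}$. The encoding is injective, so $k\le n$, and we may assume $\kappa>1500$. Let $p=1001/\kappa$. Let $W\subseteq[n]$ contain each coordinate independently with probability $p$.

We show that, for every message $x$ and index $i$, the bit $x_i$ can be recovered from $(W,C(x)|_W)$ with probability at least $0.95$. For uniform $x$, Fano's inequality then gives
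$$pn\ge(1-H_2(0.05))k\ge0.7k,$$
which implies the theorem.

*Choosing a threshold.* Fix $i$. Let $\omega$ denote the decoder's coins and $S_\omega$ its query set. We may take the coin space to be finite. For each coordinate $u$ that is queried with positive probability, define its level $\ell(u)\ge0$ by
$$\Pr[u\in S_\omega]=\kappa^{-\ell(u)}.$$
Let $K_j=\{u:\ell(u)<j\}$. Then
$$\sum_{j=1}^J\kappa^{-j}|K_j|=\mathbb E_\omega\sum_{u\in S_\omega}\ \sum_{\ell(u)<j\le J}\kappa^{\ell(u)-j}\le2Q.$$

Call $j\in[J]$ *bad* for $\omega$ if, for some integer $h\ge1$, at least $h$ elements of $S_\omega$ have level in $[j,j+h)$. At most $Q$ values of $j$ are bad for a given $\omega$. To see this, repeatedly take the smallest bad $j$ not yet covered, together with its interval. These intervals are disjoint. Each contains $h$ integers and the levels of at least $h$ elements of $S_\omega$.

By averaging, some $j\in[J]$ satisfies
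$$\kappa^{-j}|K_j|+\Pr_\omega[j\text{ is bad for }\omega]\le3Q/J=0.01.$$
Fix this $j$, and put $\theta=\kappa^{-j}$, $K=K_j$ and $P_\omega=S_\omega\setminus K$. Then $|K|\le0.01/\theta\le\delta n$. Call $\omega$ *good* if $j$ is not bad for it.

*Bounding overlaps.* For good $\omega$, list $P_\omega$ as $u_1,u_2,\dots$ in order of nondecreasing level. Goodness gives $\ell(u_h)\ge j+h$. If $h$ is the largest index with $u_h\in P_{\omega'}$, then $|P_\omega\cap P_{\omega'}|\le h$. Hence
$$\mathbb E_{\omega'}\Big[\mathbf 1_{P_\omega\cap P_{\omega'}\ne\emptyset}\;p^{-|P_\omega\cap P_{\omega'}|}\Big]\le\sum_{h\ge1}\theta(p\kappa)^{-h}=\frac{\theta}{1000}=:\Lambda.\tag{4}$$

*Estimating probabilities.* For a set $\mathcal A$ of good coin outcomes, define
$$X=\sum_{\omega\in\mathcal A}X_\omega,\qquad X_\omega=\Pr[\omega]\,p^{-|P_\omega|}\,\mathbf 1_{P_\omega\subseteq W}.$$
Then $\mathbb EX=\Pr[\mathcal A]$. By (4), the sum of $\mathbb E[X_\omega X_{\omega'}]$ over ordered pairs with $P_\omega\cap P_{\omega'}\neq\emptyset$ is at most $\Lambda$. Consequently, for $a>0$,
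$$\operatorname{Var}X\le\Lambda,\qquad\Pr[X\le\mathbb EX-a]\le e^{-a^2/(2\Lambda)}.\tag{5}$$

The second bound is Janson's inequality with weights, and we recall its proof. For each $\omega$, write $X=X'+X''$, where $X'$ collects the terms whose sets meet $P_\omega$. The variable $X''$ is independent of the event $P_\omega\subseteq W$, and $X''\le X$. For $\lambda\ge0$, Harris's inequality therefore gives
$$\mathbb E[e^{-\lambda X}\mid P_\omega\subseteq W]\ge\big(1-\lambda\,\mathbb E[X'\mid P_\omega\subseteq W]\big)\,\mathbb Ee^{-\lambda X}.$$
Multiplying by $\mathbb EX_\omega$ and summing over $\omega$ yields
$$-\frac{d}{d\lambda}\ln\mathbb Ee^{-\lambda X}\ge\mathbb EX-\lambda\Lambda.$$
Integrate, and apply Markov's inequality with $\lambda=a/\Lambda$. This proves (5).

*Recovering the bit.* For $\sigma\in\{0,1\}^K$, let $c^\sigma$ be $C(x)$ with its values on $K$ replaced by $\sigma$. For a bit $b$, let $X_{\sigma,b}$ be the estimator above for the set of good $\omega$ on which the decoder, run on $c^\sigma$, does **not** output $b$. It can be computed from $(W,C(x)|_W)$.

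Call $b$ *plausible* if $X_{\sigma,b}\le1/2$ for some $\sigma$. Output a plausible bit if there is one.

For $b=x_i$ and $\sigma=C(x)|_K$, completeness gives $\mathbb EX_{\sigma,b}\le1/3$. By Chebyshev's inequality, $x_i$ fails to be plausible with probability at most $36\Lambda\le0.036$.

Now let $b\ne x_i$. Every $c^\sigma$ is within distance $\delta n$ of $C(x)$, so soundness gives $\mathbb EX_{\sigma,b}\ge2/3-0.01$. Apply (5) with $a=0.15$ and take a union bound over $\sigma$. The bit $b$ is plausible with probability at most
$$2^{0.01/\theta}e^{-11.25/\theta}\le e^{-11}.$$
The total failure probability is below $0.05$. ∎
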